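\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsthm,amssymb,amsmath,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\area}{area}
\def\RR{\mathbb{R}}
\def\T{\mathcal{T}}
\def\C{\mathcal{C}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}

\title{All triangulations of a random point set are small}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $d\ge 3$, let $f_d(n)$ be the largest number such that every set of $n$ points
in general position in $\RR^d$ has a triangulation with at least $f_d(n)$
simplices. The problem of estimating this function was posed by Edelsbrunner,
Preparata, and West in 1990. The known lower bounds are linear, while the upper
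bound of Brass is $O(n^{5/3})$ for $d=3$ and has exponent close to $d/2$ for
large $d$.

We prove $f_d(n)=O(n\log^{d^2}n)$, which determines $f_d(n)$ up to a
polylogarithmic factor in every fixed dimension. The bound is attained by random
sets: with high probability, \emph{every} triangulation of $n$ independent uniform
points from a convex body has $O(n\log^{d^2}n)$ simplices.

As a consequence, power diagrams of random sites have near-linear complexity
simultaneously for all choices of weights.
\end{abstract}

\section{Introduction}

Let $S$ be a set of $n\ge d+1$ points in $\RR^d$ in \emph{general position},
meaning that no $d+1$ of them lie in a common hyperplane. A \emph{triangulation}
of $S$ is a geometric simplicial complex with vertex set $S$ whose union is
$\conv(S)$. Its \emph{size} is the number of its $d$-dimensional simplices. We
write $\tau(S)$ for the largest size of a triangulation of $S$.

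In the plane, Euler's formula shows that all triangulations of $S$ have the same
size, which is less than $2n$. For $d\ge3$, the size depends on the triangulation.
It is always at least $n-d$ and at most $O(n^{\lceil d/2\rceil})$, and points on
the moment curve have triangulations whose size is of the latter order; see the
book by De Loera, Rambau, and Santos~\cite{DRS}.

It is natural to ask how large a triangulation can be found in \emph{every} point
set. That is, we want to estimate
\[
f_d(n)=\min\{\tau(S)\colon S\subseteq\RR^d\text{ is in general position and }|S|=n\}.
\]
This is the \emph{MinMax triangulation problem}, posed for $d=3$ by Edelsbrunner,
Preparata, and West~\cite{EPW} in 1990. The first subquadratic bound on $f_3(n)$
was found by Brass~\cite{Brass}. Using perturbed grids, he proved
\begin{equation}\label{eq-Brass}
f_3(n)=O(n^{5/3})\qquad\text{and, more generally,}\qquad
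f_d(n)=O\Bigl(n^{\frac1d+\frac{d-1}{d}\lceil d/2\rceil}\Bigr).
\end{equation}
From below, Aichholzer, Fabila-Monroy, Hackl, Huemer, and Urrutia~\cite{AFHHU}
showed
\begin{equation}\label{eq-lower}
f_d(n)\ge dn+\Omega(\log n)
\end{equation}
for every fixed $d\ge3$. They used large triangulations to find empty
monochromatic simplices in colored point sets. We are not aware of any improvement
of~\eqref{eq-Brass}, or of any superlinear lower bound.

For random point sets, one particular triangulation is well understood.
Dwyer~\cite{Dwyer} proved that the Delaunay triangulation of $n$ independent
uniform points from a ball has expected size $O(n)$. This says little about
$\tau(S)$, because the largest triangulation is chosen after the points are known.
Its simplices may be any of the \emph{empty simplices} of $S$, those containing no
further point of $S$, and every set in general position has $\Omega(n^d)$ of them.

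B\'ar\'any and F\"uredi~\cite{BF} showed that a random set has only $O(n^d)$ empty
simplices in expectation. Balko, Scheucher, and Valtr~\cite{BSV} extended this bound
to \emph{$k$-islands}, which are the $k$-element subsets $I$ of $S$ with
$\conv(I)\cap S=I$. Their idea is to list the points of an island in a suitable
order, in which each point after the first $d$ is confined to a small region
determined by its predecessors. Then only the first $d$ points contribute a factor
of $n$ to the count.

In this paper, we show that a large triangulation forces a long ordering of this
kind, with regions so small that it cannot occur in a random set. This solves the
MinMax triangulation problem up to a polylogarithmic factor in all dimensions.

\section{Our results}

The dimension $d\ge3$ is fixed, and the constants in the asymptotic notation depend
only on $d$. Logarithms are to base $2$. We write $\lambda_d$ for the Lebesgue
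measure in $\RR^d$. A \emph{convex body} is a compact convex set with nonempty
interior.

\subsection{The size of triangulations}

Our main result applies to independent points with bounded densities, which need
not be identically distributed. Uniformly distributed points correspond to the case
$\phi=1$.

\begin{theorem}\label{thm-random}
For every $d\ge3$, there is a constant $C=C(d)$ with the following property. Let
$K\subseteq\RR^d$ be a convex body with $\lambda_d(K)=1$, let $\phi\ge1$, and let
$S$ be a set of $n\ge d+1$ independent random points of $K$, each having a density
bounded by $\phi$. Then, with probability at least $1-n^{-(d+1)}$, every
triangulation of every subset of $S$ has size at most
\[C\cdot\phi\cdot n\log^{d^2}n.\]
\end{theorem}

Since $\tau(S)\le n^{d+1}$ always holds, the expected value of $\tau(S)$ is in
$O(\phi\, n\log^{d^2}n)$ as well. Uniform random points are in general position
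with probability $1$, so we also obtain the following bound for the extremal
problem.

\begin{theorem}\label{thm-minmax}
For every $d\ge3$ and $n\ge d+1$, there is a set of $n$ points in general position
in $\RR^d$ all of whose triangulations have size $O(n\log^{d^2}n)$. Consequently,
\[n-d\le f_d(n)\le O(n\log^{d^2}n).\]
\end{theorem}

For $d=3$, this replaces the bound $O(n^{5/3})$ from~\eqref{eq-Brass} by
$O(n\log^9n)$. In higher dimensions, it lowers the exponent of $n$ from about $d/2$
to $1$, which is optimal. We have not tried to optimize the power of the logarithm.
Our argument does not decide whether the logarithmic factor can be removed, so it
remains open whether $f_d(n)=O(n)$.

\subsection{Power diagrams and the number of triangulations}

Given weights $w\colon S\to\RR$, the \emph{power diagram} of $S$ assigns to each
$p\in S$ the cell of all points $x\in\RR^d$ for which $p$ minimizes
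$\|x-p\|^2-w(p)$. Equal weights give the Voronoi diagram. In the worst case, a
power diagram has $\Theta(n^{\lceil d/2\rceil})$ faces~\cite{Aur}. For random
sites, no choice of weights comes close to this.

\begin{corollary}\label{cor-power}
Let $S$ be as in Theorem~\ref{thm-random}. With probability at least
$1-n^{-(d+1)}$, for every $w\colon S\to\RR$, the power diagram of $S$ with weights
$w$ has $O(\phi\, n\log^{d^2}n)$ faces.
\end{corollary}

In contrast with Dwyer's theorem~\cite{Dwyer}, the weights here may depend on the
sites in an arbitrary way. The price is the polylogarithmic factor.

Points on the moment curve have $2^{\Omega(n^{\lfloor d/2\rfloor})}$
triangulations; see~\cite{DRS}. For $d\ge4$, random sets have far fewer.

\begin{corollary}\label{cor-count}
Let $S$ be a set of $n$ independent uniform points from a convex body in $\RR^d$.
With probability at least $1-n^{-(d+1)}$, the number of triangulations of $S$ is at
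most $2^{O(n\log^{d^2+1}n)}$.
\end{corollary}

\section{Proofs of Theorem~\ref{thm-random} and Theorem~\ref{thm-minmax}}

Let $K$, $\phi$, and $S$ be as in Theorem~\ref{thm-random}. Unless stated
otherwise, a \emph{simplex} of a triangulation is $d$-dimensional. We identify a
face with its vertex set, and we write $\area(F)$ for the $(d-1)$-dimensional
volume of a facet $F$.

We begin with an outline. The simplices of a triangulation have disjoint interiors,
so only few of them have large volume; this observation also underlies the
construction of Brass~\cite{Brass}. If a simplex has small volume and $F$ is one of
its larger facets, then the opposite vertex lies in a small region determined by
$F$ (Lemma~\ref{lem-box}). Passing from simplex to simplex through such facets, we
meet a sequence of points, each confined to a small region determined by the
earlier ones. We call such a sequence a chain. A random set has no chain of
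logarithmic length (Lemma~\ref{lem-noChain}), so only polylogarithmically many
simplices can be reached in this way from a given facet
(Lemma~\ref{lem-cluster}). On the other hand, a comparison of areas shows that
every simplex of small volume can be reached from a simplex of large volume or from
the boundary (Lemma~\ref{lem-anchor}). Together, these facts bound the size of the
triangulation.

The enclosing simplex below, Lemma~\ref{lem-box}, and the point-by-point exposure
in Lemma~\ref{lem-noChain} adapt the method of Balko, Scheucher, and
Valtr~\cite{BSV}. In their setting, the ordering is supplied by the convexity of an
island. Here it has to be extracted from the triangulation, which is the purpose of
Lemmas~\ref{lem-cluster} and~\ref{lem-anchor}.

We first enclose $K$ in a simplex. Let $\Delta$ be a simplex of maximum volume
contained in $K$. Every point of $K$ has all its barycentric coordinates with
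respect to $\Delta$ at most $1$, since otherwise it could replace a vertex of
$\Delta$ and increase the volume. The points with this property form a simplex
$\Delta^*$, homothetic to $\Delta$ with ratio $-d$. Hence
\begin{equation}\label{eq-enclosing}
K\subseteq\Delta^*\qquad\text{and}\qquad\lambda_d(\Delta^*)\le d^d.
\end{equation}
Let $V$ be the vertex set of $\Delta^*$. It does not depend on $S$. With
probability $1$, the set $S\cup V$ consists of $n+d+1$ points in general position,
and we assume this from now on. In particular, $S$ lies in the interior of
$\Delta^*$.

We use the parameters
\begin{equation}\label{eq-parameters}
k=d+\lceil(2d+1)\log n\rceil,\quad
t=2(2k)^{d-1},\quad
\kappa=(d+1)t,\quad
v=\frac{1}{2\phi n\,(4k)^d\,\kappa^{d-1}}.
\end{equation}
A simplex is \emph{small} if its volume is at most $v$, and it is \emph{large}
otherwise. A facet $F$ of a simplex $\sigma$ is \emph{wide for $\sigma$} if every
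facet of $\sigma$ has area at most $\kappa\cdot\area(F)$. Note that a facet shared
by two simplices may be wide for just one of them.

Let $F=\{y_1,\dots,y_d\}$ be a set of affinely independent points. For
$x\in\RR^d$, write the orthogonal projection of $x$ to $\aff(F)$ as
$\sum_{i=1}^d\alpha_i(x)y_i$, where $\sum_{i=1}^d\alpha_i(x)=1$. We define
\[
B(F)=\bigl\{x\in\RR^d\colon |\alpha_i(x)|\le\kappa\text{ for all }i
\text{ and }\lambda_d(\conv(F\cup\{x\}))\le v\bigr\}.
\]
The volume of this region can be bounded independently of the shape of $F$.

\begin{lemma}\label{lem-box}
The set $B(F)$ has the following two properties.
\begin{enumerate}[label=(\roman*)]
\item $\lambda_d(B(F))\le 2^d\,d!\,\kappa^{d-1}v$.
\item If $\sigma=\conv(F\cup\{x\})$ is a small simplex and $F$ is wide for
$\sigma$, then $x\in B(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection of $B(F)$ to $\aff(F)$ is contained in the parallelepiped
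\[\Bigl\{y_d+\sum_{i=1}^{d-1}\alpha_i(y_i-y_d)\colon
|\alpha_1|,\dots,|\alpha_{d-1}|\le\kappa\Bigr\},\]
whose $(d-1)$-dimensional volume is $(2\kappa)^{d-1}(d-1)!\,\area(F)$. Every point
of $B(F)$ is at distance at most $dv/\area(F)$ from $\aff(F)$. Multiplying the
first quantity by twice the second gives~(i).

For~(ii), let $F_i=(F\setminus\{y_i\})\cup\{x\}$. The orthogonal projection of the
facet $F_i$ to $\aff(F)$ has area $|\alpha_i(x)|\cdot\area(F)$. Projecting does not
increase the area, so $|\alpha_i(x)|\le\area(F_i)/\area(F)\le\kappa$. The volume
condition holds because $\sigma$ is small.
\end{proof}

A \emph{chain} is a sequence $q_1,\dots,q_k$ of $k$ distinct points of $S$ such
that, for every $i\in\{d+1,\dots,k\}$, we have $q_i\in B(F)$ for some $d$-element
set $F\subseteq V\cup\{q_1,\dots,q_{i-1}\}$. The next lemma is the only
probabilistic step of the proof.

\begin{lemma}\label{lem-noChain}
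The probability that $S$ contains a chain is at most $n^{-(d+1)}$.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_n$ be the random points of $S$. Fix distinct indices
$j_1,\dots,j_k$ and reveal the points $q_i=p_{j_i}$ one at a time. Let $i>d$ and
condition on $q_1,\dots,q_{i-1}$. The set $V\cup\{q_1,\dots,q_{i-1}\}$ has
$i+d\le 2k$ elements, and therefore at most $(2k)^d/d!$ subsets $F$ of size $d$. By
part~(i) of Lemma~\ref{lem-box}, the union of the corresponding regions $B(F)$ has
volume at most $(4k)^d\kappa^{d-1}v$. The point $q_i$ is independent of its
predecessors and has density at most $\phi$. It thus falls into this union with
conditional probability at most
\[\phi\,(4k)^d\kappa^{d-1}v=\frac1{2n}.\]
It follows that $q_1,\dots,q_k$ is a chain with probability at most
$(2n)^{-(k-d)}$. There are at most $n^k$ choices of the indices, so a chain exists
with probability at most
\[n^k(2n)^{-(k-d)}=n^d\,2^{-(k-d)}\le n^{-(d+1)}.\qedhere\]
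\end{proof}

From now on, we assume that $S$ contains no chain. We fix an arbitrary
triangulation $\T$ of a set $S'\cup V$ with $S'\subseteq S$. The union of $\T$ is
$\Delta^*$. Since $S'$ lies in the interior of $\Delta^*$, each facet of a simplex
of $\T$ either is one of the $d+1$ facets of $\Delta^*$ or belongs to exactly two
simplices of $\T$.

We need the following standard estimate, which says that many simplices must have
many vertices.

\begin{lemma}\label{lem-vertices}
If a family of simplices of $\T$ has $u$ vertices in total, then it has at most
$2u^{d-1}$ members.
\end{lemma}

\begin{proof}
Let $G$ be a set of $d-2$ of the $u$ vertices. Project $\RR^d$ along $\aff(G)$ onto
$\RR^3$ so that $G$ is mapped to the origin. The members of the family that contain
$G$ span three-dimensional simplicial cones with apex at the origin, any two of
which meet in a common face. These cones intersect the unit sphere in spherical
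triangles, which are distinct faces of a simple plane graph with at most $u$
vertices. By Euler's formula, there are at most $2u$ of them. The number of choices
of $G$ is at most $u^{d-2}$.
\end{proof}

For distinct small simplices $\sigma$ and $\sigma'$ of $\T$, we write
$\sigma\to\sigma'$ if they share a facet that is wide for $\sigma$. Let $F$ be a
$(d-1)$-dimensional face of $\T$. The \emph{cluster} $\C(F)$ consists of all small
simplices $\sigma$ of $\T$ for which there is a sequence
\begin{equation}\label{eq-path}
\sigma=\sigma_0\to\sigma_1\to\cdots\to\sigma_r
\end{equation}
of small simplices, with $r\ge0$, such that $F$ is a wide facet of $\sigma_r$.

\begin{lemma}\label{lem-cluster}
Every cluster contains at most $t$ simplices.
\end{lemma}

\begin{proof}
Order the simplices $\sigma\in\C(F)$ by the length $r$ of a shortest
sequence~\eqref{eq-path}, breaking ties arbitrarily. Each $\sigma\in\C(F)$ then has
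a wide facet $F_\sigma$ that either equals $F$ or is a facet of an earlier simplex.

We list the vertices of the cluster as follows. First, we write down the $d$
vertices of $F$. Then we go through the simplices in the chosen order. When we
reach $\sigma$, all vertices of $F_\sigma$ are already listed, and we append the
remaining vertex $x$ of $\sigma$ unless it is listed too. By part~(ii) of
Lemma~\ref{lem-box}, we have $x\in B(F_\sigma)$.

Now delete the points of $V$ from the list. What remains is a sequence of distinct
points of $S$. The surviving vertices of $F$ are among its first $d$ terms. Hence
every term after the first $d$ lies in a region $B(F')$, where $F'$ consists of
earlier terms and points of $V$. As $S$ contains no chain, the sequence has at most
$k-1$ terms. The cluster therefore has at most $(k-1)+(d+1)\le2k$ vertices, and
Lemma~\ref{lem-vertices} gives $|\C(F)|\le2(2k)^{d-1}=t$.
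\end{proof}

We call a $(d-1)$-dimensional face of $\T$ an \emph{anchor} if it is a facet of
$\Delta^*$ or a facet of a large simplex of $\T$. The following lemma shows that
the clusters of the anchors cover all small simplices. It also explains our choice
of $\kappa$.

\begin{lemma}\label{lem-anchor}
Every small simplex of $\T$ belongs to $\C(F)$ for some anchor $F$.
\end{lemma}

\begin{proof}
Let $\B$ be the set of small simplices that belong to the cluster of no anchor, and
suppose that $\B$ is nonempty. Let $\sigma\in\B$ and let $F$ be a wide facet of
$\sigma$. Since $\sigma\in\C(F)$, the facet $F$ is not an anchor. Thus $F$ is shared
with a second simplex $\sigma'$, this simplex is small, and $\sigma\to\sigma'$.
Every cluster containing $\sigma'$ also contains $\sigma$, so $\sigma'\in\B$. We
have shown that every wide facet of a simplex from $\B$ leads to another simplex
from $\B$.

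For $\sigma\in\B$, let $R(\sigma)\subseteq\B$ be the set of simplices reachable
from $\sigma$ by following zero or more arrows. Let $\D$ be one of the sets
$R(\sigma)$ of minimum cardinality. For every $\sigma'\in\D$, we have
$R(\sigma')\subseteq\D$, and so $R(\sigma')=\D$. Hence $\D$ has the following two
properties:
\begin{enumerate}[label=(D\arabic*)]
\item\label{item-closed} every wide facet of a simplex from $\D$ is shared with
another simplex from $\D$,
\item\label{item-connected} every simplex from $\D$ is reachable from every other
one.
\end{enumerate}

Let $F^*$ have the largest area among all facets of simplices from $\D$, and set
$A=\area(F^*)$. Then $F^*$ is wide for some simplex from $\D$. By
\ref{item-connected}, we have $\D\subseteq\C(F^*)$, and Lemma~\ref{lem-cluster}
gives $|\D|\le t$.

Call a facet \emph{outer} if it belongs to exactly one simplex from $\D$. By
\ref{item-closed}, an outer facet is not wide for this simplex, so its area is less
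than $A/\kappa$. There are at most $(d+1)t=\kappa$ outer facets. Their total area
is therefore less than $A$.

On the other hand, for almost every point $y$ of the facet $F^*$, the line through
$y$ orthogonal to $F^*$ avoids all faces of $\T$ of dimension at most $d-2$. Orient
this line and consider its last point in the union of the simplices from $\D$. At
this point, the line leaves a simplex from $\D$ through the relative interior of a
facet and does not enter another simplex from $\D$. This facet is thus outer. We
conclude that the orthogonal projections of the outer facets to $\aff(F^*)$ cover
almost all of $F^*$. Their total area is then at least $A$, a contradiction.
\end{proof}

It remains to put the lemmas together.

\begin{proof}[Proof of Theorem~\ref{thm-random}]
By Lemma~\ref{lem-noChain}, with probability at least $1-n^{-(d+1)}$, the set $S$
contains no chain. Assume that this is the case, and let $\T_0$ be any
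triangulation of a subset $S'$ of $S$.

We add the points of $V$ one at a time. Each of them lies outside the convex hull
of the points present so far, and we join it to all boundary facets of the current
triangulation that are visible from it. This is the usual placing
construction~\cite{DRS}. It yields a triangulation $\T$ of $S'\cup V$ that contains
$\T_0$, so it suffices to bound the size of $\T$.

Let $N$ be the number of large simplices of $\T$. Their interiors are disjoint, and
so~\eqref{eq-enclosing} implies $N\le d^d/v$. There are at most $(d+1)(N+1)$
anchors. By Lemmas~\ref{lem-cluster} and~\ref{lem-anchor}, the number of small
simplices is at most $(d+1)(N+1)t$. Using $v\le1$ and~\eqref{eq-parameters}, we see
that the size of $\T$ is at most
\begin{align*}
N+(d+1)(N+1)t&\le(d+2)\,t\cdot\frac{2d^d}{v}\\
&=4(d+2)\,d^d\cdot\phi n\cdot t\,(4k)^d\,\kappa^{d-1}.
\end{align*}
Both $t$ and $\kappa$ are in $O(k^{d-1})$, so
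\[t\,(4k)^d\,\kappa^{d-1}=O\bigl(k^{(d-1)+d+(d-1)^2}\bigr)=O(k^{d^2}).\]
Since $k=O(\log n)$, the size of $\T$ is in $O(\phi\,n\log^{d^2}n)$, with a
constant that depends only on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-minmax}]
Apply Theorem~\ref{thm-random} to $n$ independent uniform points from the unit
cube. With positive probability, they are in general position and all their
triangulations have size $O(n\log^{d^2}n)$.

For the lower bound, take any triangulation of any set of $n$ points in general
position. Its simplices can be ordered so that each of them, except the first,
shares a facet with an earlier one. The first simplex has $d+1$ vertices and each
further simplex adds at most one vertex. Hence there are at least $n-d$ simplices.
\end{proof}

\section{Proofs of Corollary~\ref{cor-power} and Corollary~\ref{cor-count}}

In both proofs, we assume that $S$ is in general position and satisfies the
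conclusion of Theorem~\ref{thm-random}. We write
$M=\lceil C\phi\,n\log^{d^2}n\rceil$.

\begin{proof}[Proof of Corollary~\ref{cor-power}]
Let $w\colon S\to\RR$ be arbitrary, and lift each $p\in S$ to the point
$(p,\|p\|^2-w(p))\in\RR^{d+1}$. The lower faces of the convex hull of the lifted
points project to the faces of a polyhedral subdivision of $\conv(S)$. The faces of
the power diagram are in one-to-one correspondence with the faces of this
subdivision~\cite{Aur}.

A sufficiently small generic perturbation of $w$ refines the subdivision to a
triangulation of a subset of $S$; see~\cite{DRS}. This triangulation has size at
most $M$, so it has at most $2^{d+1}M$ faces of all dimensions. Refining does not
decrease the number of faces, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-count}]
After scaling, the convex body has volume $1$ and we can take $\phi=1$. A
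triangulation of $S$ is determined by the set of its simplices, which has at most
$M$ elements, each chosen from $\binom{n}{d+1}<n^{d+1}$ possibilities. The number
of triangulations is therefore at most $n^{(d+1)M}=2^{O(n\log^{d^2+1}n)}$.
\end{proof}

\end{document}
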